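\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathbf i}
\newcommand{\bb}{\mathbf b}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Infinite dimensional ensembles for energy supercritical NLS]
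{Almost sure global well-posedness on infinite dimensional ensembles for the energy supercritical NLS on the unit ball of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Schr\"odinger equation with nonlinearity $|u|^{2q}u$, for any real $q\ge1$, on the unit ball of $\R^3$. We construct invariant probability measures on radial $H^4$ functions for which the equation is almost surely globally well-posed, with Sobolev bounds that are uniform in time and with uniqueness in the energy class. The mass may be given any absolutely continuous distribution, and every set of finite Hausdorff dimension has measure zero. By contrast, the theorems of Sy and Yu in the energy supercritical range $q>2$ do not exclude a measure carried by a surface of standing waves. Our measures live on infinite dimensional invariant tori, which we show to accumulate on ground states of every size. The proof iterates a KAM theorem and exploits the concentration of radial eigenfunctions at the center of the ball.

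\noindent\textbf{Classification:} 35Q55, 37K55, 37L50, 35B15, 28D05.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Theta$ be the unit ball of $\R^3$ and let $q\ge1$ be real. This paper concerns radial solutions of the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\partial_tu=\ii(\Delta u-|u|^{2q}u),\qquad u|_{\partial\Theta}=0,\qquad u(0)=u_0 .
\end{equation}
Its conserved mass and energy are
\[
M(u)=\int_\Theta|u|^2,\qquad E(u)=\int_\Theta\frac12|\nabla u|^2+\frac{|u|^{2q+2}}{2q+2}.
\]
The scaling exponent is $s_c=\frac32-\frac1q$. For $q>2$ it exceeds $1$, and the equation is called energy supercritical.

Sy and Yu \cite{SY} obtained almost sure global well-posedness (GWP) for \eqref{NLS} with respect to certain invariant measures. The strength of such a result depends on how many solutions the measure sees. We have three aims:
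\begin{enumerate}
\item to prove almost sure GWP for an invariant measure that is infinite dimensional, for data of all sizes;
\item to obtain, for every real $q\ge1$, classical solutions that are unique in the energy class;
\item to replace estimates on the growth of Sobolev norms by bounds that are uniform in time.
\end{enumerate}

\subsection{History and related works}

\subsubsection{Deterministic theory}
Radial local well-posedness on the ball above the scaling exponent is due to Anton \cite{An} for $q=1$, and is extended to integer $q$ in \cite{SY}. In the supercritical range, smooth solutions of defocusing equations can blow up. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} proved this in several dimensions $d\ge5$. Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} have now obtained radial blow-up in $\R^3$, for $q=13$.

\subsubsection{Supercritical regime and probabilistic methods}
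The use of invariant measures to globalize solutions goes back to Bourgain \cite{Bo}. For the radial cubic equation on $\Theta$, Bourgain and Bulut \cite{BoBu} treated the Gibbs measure; see \cite{BCST} for rougher data. Gaussian data are less promising in the supercritical range. According to the preprint \cite{OA}, for a large odd power on $\T^{12}$ they can blow up with positive probability, however smooth they are.

The known supercritical results combine Bourgain's argument with the fluctuation-dissipation method of Kuksin and Shirikyan \cite{KS}, as Sy \cite{Sy} first did on the torus. There are two main theorems in \cite{SY}. For integer $q$ and $s_c<\beta\le\frac32$, the first gives an invariant measure on $H^\beta$ and a global flow along which the $H^{\beta-}$ norm is $O(\xi(\ln(1+t)))$, with $\xi$ a prescribed increasing concave function. For real $q>2$ and $1<\beta\le s_c$, the second gives a stationary global flow, without a growth estimate. The measures charge arbitrarily large data, and the laws of $M$ and $E$ have densities (compare \cite{Sh}). Gueye, Longmou-Moffo and Sy \cite{GLS} have since treated compact manifolds of dimension $d\ge3$, with growth $(1+|t|)^\epsilon$ and an absolutely continuous law for the $L^2$ norm.

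These conclusions say little about the size of the ensemble. Equation \eqref{NLS} has standing waves $e^{-\ii\lambda t}Q_\lambda$ for $\lambda>\pi^2$, where the \emph{ground state} $Q_\lambda$ is the positive solution of
\begin{equation}\label{eqQ}
-\Delta Q+Q^{2q+1}=\lambda Q,\qquad Q|_{\partial\Theta}=0 .
\end{equation}
If $\lambda$ is drawn with a positive density and $\theta$ uniformly, then the law of $e^{-\ii\theta}Q_\lambda$ has all the properties just listed, although it lives on a surface. To our knowledge, it has not been proved that the measures of \cite{SY} are not of this form.

\subsubsection{Invariant tori}
Small quasi-periodic solutions of NLS were constructed by Kuksin and P\"oschel \cite{KP} on an interval, and by Wang \cite{Wa} for supercritical equations on tori. P\"oschel \cite{Po2} obtained almost periodic solutions by adding one frequency at a time, with a potential as an external parameter. Berti and Biasco \cite{BB} carried out finitely many such steps without external parameters. The first infinite iteration without them is due to Bernier, Gr\'ebert and Robert \cite{BGR}, for NLS on the circle. It was followed by full dimensional tori for the same equation \cite{BP}, and by results for perturbed mKdV \cite{WY} and generalized Benjamin--Ono equations \cite{Hu}. The last four works concern equations on the circle, near zero or near a constant state.

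\subsection{Main results}

\subsubsection{Statements of the main results}
The spaces $H^s_{rad}$ are defined in Section \ref{secP}. An \emph{energy solution} is a distributional solution $v$ of \eqref{NLS}, radial or not, that is weakly continuous from $\R$ to $H^1_0\cap L^{2q+2}$ and satisfies $E(v(t))\le E(v(0))$. Put
\[
\mathcal D(w)=\|w\|_{H^1}^2+\|w\|_{L^{2q+2}}^{2q+2}.
\]

\begin{thm}[Almost sure GWP on an infinite dimensional ensemble]\label{thm1}
Let $q\ge1$ be real and let $\mathfrak m$ be any absolutely continuous probability measure on $(0,\infty)$. There are a $\sigma$-compact set $\Sigma=\Sigma_q\subset H^4_{rad}$ and a Borel probability measure $\mu=\mu_{q,\mathfrak m}$ with the following properties.
\begin{enumerate}
\item $\mu(\Sigma)=1$.
\item For each $u_0\in\Sigma$, \eqref{NLS} has a solution $u(t)=\phi_tu_0$ in $C(\R,H^4_{rad})\cap C^1(\R,H^2_{rad})$. It is almost periodic in $H^4$, and in particular
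\[
\sup_{t\in\R}\|\phi_tu_0\|_{H^4}<\infty .
\]
\item It is the only energy solution with datum $u_0$. More precisely, there is $C=C(u_0)$ such that every energy solution $v$ satisfies
\begin{equation}\label{stab}
\mathcal D(v(t)-u(t))\le Ce^{C|t|}\,\mathcal D(v(0)-u_0).
\end{equation}
\item The flow is continuous on $\Sigma$ in the $H^2$ topology, $\phi_t\Sigma=\Sigma$, and $\phi_t$ preserves $\mu$.
\item The law of $M$ under $\mu$ is $\mathfrak m$, and the law of $E$ is absolutely continuous.
\item $\mu(K)=0$ for every Borel set $K\subset L^2$ of finite Hausdorff dimension. Moreover, no solution starting in $\Sigma$ is a standing wave, or even quasi-periodic.
\end{enumerate}
\end{thm}

We deduce this from a deterministic statement. Let $\T=\R/2\pi\Z$, and give $\T^{\N}$ and $\R^{\N}$ the product topologies.

\begin{thm}[Infinite dimensional tori of arbitrary size]\label{thm2}
Let $q\ge1$, let $I\subset(\pi^2,\infty)$ be a compact interval, and let $\delta>0$. There are a compact set $\Lambda\subset I$ with $|I\setminus\Lambda|<\delta$ and continuous maps $\omega:\Lambda\to\R^{\N}$ and $U:\Lambda\times\T^{\N}\to H^4_{rad}$ such that, for $\lambda\in\Lambda$:
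\begin{enumerate}
\item $t\mapsto U(\lambda,\theta+t\omega(\lambda))$ solves \eqref{NLS} for every $\theta$;
\item the numbers $\omega_1(\lambda),\omega_2(\lambda),\dots$ are rationally independent, and $U(\lambda,\cdot)$ is injective;
\item for each $n$ and each fixed $(\theta_i)_{i>n}$, the map $(\theta_1,\dots,\theta_n)\mapsto U(\lambda,\theta)$ is a $C^1$ immersion of $\T^n$ into $H^2_{rad}$;
\item $\|U(\lambda,\theta)-e^{-\ii\theta_1}Q_\lambda\|_{H^4}<\delta$ for every $\theta$;
\item $M(U(\lambda,\theta))-M(Q_\lambda)$ and $E(U(\lambda,\theta))-E(Q_\lambda)$ are independent of $\theta$ and $\delta$-Lipschitz in $\lambda$.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item Since $H^4_{rad}\subset H^\beta_{rad}$, one measure serves all the pairs $(q,\beta)$ in both theorems of \cite{SY}. The integral identities stated there can also be imposed; see Remark \ref{rmkId}.
\item The main new conclusion is Theorem \ref{thm1}(6). It is not a small data effect: by (5), $\mu$ may be concentrated on masses larger than any given number.
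\item Our measures are not obtained as inviscid limits, and we do not determine the dimension of the measures of \cite{SY}. Nor do we claim full support, since each torus is close to a circle of ground states.
\end{enumerate}
\end{rmk}

\subsubsection{Discussion on the setting}

\paragraph{$\bullet$ \it Large data and real powers}
We perturb around $Q_\lambda$, which is neither small nor explicit. This has two advantages. The nonlinearity is analytic near $Q_\lambda$ even when $q$ is not an integer. Also, the solution does not vanish at the center of the ball, where the high modes interact.

\paragraph{$\bullet$ \it The three dimensional ball}
The radial eigenfunctions $e_m$ concentrate at the origin, and $\int e_j^2e_m^2$ is close to $\pi^2\min(j,m)$. This concentration causes a loss in Strichartz estimates, but here it supplies the twist needed for KAM theory. The argument uses the geometry, and it does not extend to the general manifolds of \cite{GLS}.

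\subsubsection{Outline of the proofs}

\paragraph{$\bullet$ \it Theorem \ref{thm2}}
We follow the scheme of \cite{Po2,BB,BGR}. Given a family of $n$-dimensional elliptic tori, we excite one more mode $j$ with a tiny action $\xi$, average, and apply a KAM theorem. The difficulty is to keep enough nondegeneracy to continue forever.

Our main estimate is Proposition \ref{propT}. For some $\kappa>0$ and large $j$, the new frequency has $\xi$-derivative $\kappa j+o(j)$, while the $m$-th normal frequency has $\xi$-derivative $2\kappa\min(j,m)+o(j)$. We read this off from the equation itself, so the KAM theorem can be used as a black box. A twist that grows with the new site is also the mechanism in Huang's work \cite{Hu}. There the other derivatives stay bounded, whereas here they are as large as the twist and can cancel it.

The cancellations are controlled through the limit $c$ of the normal frequency shifts. We require $k\cdot\omega+dc\notin\pi^2\Z$ for $1\le|d|\le4$. At the next stage such a combination moves with $\xi$ unless the new frequency has coefficient $-2d$. In that case it is close to an old combination with $d-2d=-d$ in place of $d$. Thus the same finite range of $d$ suffices at every stage.

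\paragraph{$\bullet$ \it Theorem \ref{thm1}}
We average the Haar measures of the tori, using the mass as a label. Uniqueness comes from the relative energy argument of Struwe \cite{St}.

\subsection{Organization of the paper}
Section \ref{secP} sets up families of tori and describes their linearized dynamics. Section \ref{secQ} builds the first family from the ground states. Section \ref{secN} computes the normal form associated with one high mode. Theorem \ref{thm2} is proved in Section \ref{secT} and Theorem \ref{thm1} in Section \ref{secM}. The KAM theorem is stated in Appendix \ref{secA}.

\section{Preliminaries}\label{secP}

\subsection{Notation}
We write $\N=\{1,2,\dots\}$, $r=|x|$ and $\langle k\rangle=1+|k|$. The symbol $\Av$ denotes the average over all angles present. For a finitely supported integer sequence $l$, let $|l|=\sum|l_m|$ and $[l]=\sum l_mm^2$. The $m$-th unit sequence is $\mathbf 1_m$.

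The measure on $\Theta$ is normalized to be $r^2dr$ on radial functions. We put
\[
\langle u,v\rangle=\re\int_\Theta u\bar v,\qquad \varpi(u,v)=2\langle u,\ii v\rangle,\qquad H=2E .
\]
Then \eqref{NLS} reads $\partial_tu=X_H(u)$, where $\varpi(v,X_H)=dH(v)$. On $\C=\R^2$ let $G(u)=|u|^{2q+2}/(2q+2)$ and $f(u)=\nabla G(u)=|u|^{2q}u$. Derivatives of $f$ and $G$ are real derivatives.

\subsection{$H^s_{rad}$ spaces}
The functions $e_m=\sqrt2\sin(m\pi r)/r$ form an orthonormal basis of radial $L^2$, and $-\Delta e_m=\pi^2m^2e_m$. They satisfy
\[
|e_m|\lesssim\hat e_m:=\min(m,1/r).
\]
Let $H^s=H^s_{rad}$ be the space of sums $\sum u_me_m$ with $\sum m^{2s}|u_m|^2<\infty$. Thus $u\in H^2$ if and only if $ru\in H^2(0,1)\cap H^1_0(0,1)$. We have $H^2\subset L^\infty\cap W^{1,4}$, and $f''$ is locally Lipschitz because $q\ge1$. Hence $f:H^2\to H^2$ is Lipschitz on bounded sets, and \eqref{NLS} is locally well-posed in $H^2$.

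\begin{lem}\label{lemF}
The set $\cO=\{u\in H^2:\inf_{r<1}|u|/e_1>0\}$ is open, and $f:\cO\to H^2$ is real analytic. The coefficients of $f'(u)$ are analytic in $u\in\cO$ with values in an algebra $\mathcal A\subset H^1(0,1)$ of multipliers of $H^2$. Those of $f''(u)$ and $f'''(u)$ are analytic with values in $C[0,1]$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemF}]
Let $\mathcal A=\{u/e_1:u\in H^2\}$, with the norm inherited from $H^2$. By Hardy's inequality, $w\in\mathcal A$ if and only if $w\in H^1(0,1)$ and $\sin(\pi r)w''\in L^2(0,1)$. For such $w$, both $w$ and $\sin(\pi r)w'$ are bounded. By the Leibniz rule, $\mathcal A$ is a unital Banach algebra in which every function without zeros on $[0,1]$ is invertible. It contains $e_1^{2q}\in C^2[0,1]$. For $u=e_1w$ we have
\[
f(u)=e_1\cdot e_1^{2q}(w\bar w)^qw,\qquad f^{(k)}(u)=e_1^{2q+1-k}f^{(k)}(w)\quad(k\le3).
\]
The holomorphic functional calculus, applied to the powers of $w\bar w$, gives all the assertions.
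\end{proof}

\subsection{Families of tori}
Let $\cN\subset\N$ have finite complement, and let $\hh$ be the space of complex sequences $(z_m)_{m\in\cN}$ with $\|z\|^2=\sum m^4|z_m|^2<\infty$. We equip $\T^n\times\R^n\times\hh$ with the form $dy\wedge d\theta+2\im\sum z_m\bar z_m'$, so that a Hamiltonian $F$ generates
\[
\dot\theta=\partial_yF,\qquad \dot y=-\partial_\theta F,\qquad \dot z=-\ii\partial_{\bar z}F .
\]
Treating $z$ and $\bar z$ as independent, we use the complex domains
\[
D(s,\rho)=\{|\im\theta|<s,\ |y|<\rho^2,\ \|z\|+\|\bar z\|<\rho\}.
\]
A real analytic function $F$ depending on a parameter is \emph{regular} if, on some $D(s,\rho)$, both $F$ and $X_F\in\C^{2n}\times\hh\times\hh$ are analytic, bounded, and uniformly Lipschitz in the parameter.

The monomial $e^{\ii k\cdot\theta}y^\alpha z^\gamma\bar z^{\gamma'}$ has \emph{weight} $2|\alpha|+|\gamma|+|\gamma'|$ and \emph{harmonic} $(k,\gamma'-\gamma)$. A function has weight $\ge p$ if all its monomials do. When an index $j$ is singled out, we write $\zeta=z_j$ and $z'=(z_m)_{m\ne j}$. A monomial then has \emph{type} $\zeta^ay^bz'^c$ if its degrees in $(\zeta,\bar\zeta)$, $y$ and $(z',\bar z')$ are $a$, $b$ and $c$.

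Let $\Pi\subset\R^n$ be compact. We consider normal forms
\[
N=\omega\cdot y+\sum_{m\in\cN}\Omega_m(\omega)|z_m|^2,\qquad\omega\in\Pi,
\]
for which $\omega\mapsto(\Omega_m-\pi^2m^2)_m$ is Lipschitz into $\ell^\infty$. The next lemma is the usual averaging step; its matrix estimate is that of \cite{Po}.

\begin{lem}[Averaging]\label{lemAv}
Let $P$ be regular of weight $\ge3$. Let $F$ be the part of $P$ of some given types, all of the same weight $p$ and of degree at most $2$ in $z'$. Let $F_0$ be the part of $F$ with harmonic zero. Suppose that, for some $\tau$, the nonzero harmonics $(k,l)$ of these types satisfy
\[
|k\cdot\omega+l\cdot\Omega|\gtrsim\langle[l]\rangle\langle k\rangle^{-\tau}\quad\text{on }\Pi .
\]
Then there is a regular $S$, made of monomials occurring in $F$, whose time one map $B$ fixes the torus $\{y=0,z=0\}$ pointwise and satisfies
\[
(N+P)\circ B=N+P-F+F_0+P_1
\]
with $P_1$ regular of weight $>p$.
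\end{lem}

\begin{proof}[Proof of Lemma \ref{lemAv}]
We solve $dN(X_S)=F_0-F$ by dividing each coefficient by $\ii(k\cdot\omega+l\cdot\Omega)$. The reciprocal of this divisor and its Lipschitz constant are $O(\langle k\rangle^{2\tau+1}/\langle[l]\rangle)$, and powers of $\langle k\rangle$ are absorbed by narrowing the strip. This proves that the terms of $S$ of degree $\le1$ in $z'$ are regular.

In degree $2$, each Fourier coefficient is an operator on $\hh$. After conjugation by the weights $m^2$, it is a bounded matrix $A$ on $\ell^2$. For the entry $(m,m')$ we have $\langle[l]\rangle\gtrsim\langle m-m'\rangle$, with a constant depending on $j$ and $p$. By Cauchy--Schwarz,
\[
\sum_m\Big(\sum_{m'}\frac{|A_{mm'}||x_{m'}|}{\langle m-m'\rangle}\Big)^2\le\|A\|^2\sum_{m,m'}\frac{|x_{m'}|^2}{\langle m-m'\rangle^2}\lesssim\|A\|^2\|x\|_{\ell^2}^2 .
\]
So $S$ is regular. As it has weight $p\ge3$, its flow $B^t$ exists for $|t|\le1$ on a smaller domain and fixes the torus. Taylor's formula gives
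\[
P_1=\int_0^1\{P+(1-t)(F_0-F),S\}\circ B^t\,dt,\qquad\text{where }\{P,S\}=dP(X_S).
\]
This is regular of weight $\ge p+1$.
\end{proof}

\begin{defi}\label{defF}
An \emph{$n$-family} consists of a compact set $\Pi\subset\R^n$ of positive measure and real analytic maps $\Phi_\omega$, $\omega\in\Pi$, from a fixed $D(s,\rho)$ to the complexification of $H^2$. The maps are bounded and uniformly Lipschitz in $\omega$. On the real domain, $\Phi_\omega$ is a symplectic diffeomorphism onto an open subset of $\cO$, and
\[
H\circ\Phi_\omega=\mathrm{const}+N+P,
\]
where $P$ is regular of weight $\ge3$ and contains no monomials $e^{\ii k\cdot\theta}y_iz_m$ or $e^{\ii k\cdot\theta}y_i\bar z_m$. We put
\[
U(\theta)=U_\omega(\theta)=\Phi_\omega(\theta,0,0),\qquad c(\omega)=\limsup_{m\to\infty}\,(\Omega_m(\omega)-\pi^2m^2).
\]
The family is \emph{nonresonant} if the following conditions hold.
\begin{enumerate}
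\item[(N0)] For all $\omega\in\Pi$: $k\cdot\omega+l\cdot\Omega\ne0$ whenever $(k,l)\ne0$ and $|l|\le2$.
\item[(N1)] For almost all $\omega\in\Pi$: $k\cdot\omega+dc\notin\pi^2\Z$ for all $k\in\Z^n$ and all integers $d$ with $1\le|d|\le4$.
\end{enumerate}
\end{defi}

\subsection{The linearized equation}\label{ssecL}
Fix an $n$-family. At points where $z$ is finitely supported, we have
\begin{equation}\label{conj}
\ii(\Delta\Phi-f(\Phi))=d\Phi\,X_{H\circ\Phi},
\end{equation}
because both sides have the same $\varpi$-pairing with the range of $d\Phi$. Hence $\Phi$ is analytic into $H^4$ when restricted to finitely many modes. In particular $U(\theta+t\omega)$ is an $H^4$ solution of \eqref{NLS}.

Along the torus, $d\Phi$ provides the frame
\[
\partial_iU,\qquad Y_i=\partial_{y_i}\Phi(\theta,0,0),\qquad W_m(\theta,\chi)=d\Phi(\theta,0,0)(0,0,e^{-\ii\chi}\mathbf 1_m)=e^{-\ii\chi}p_m^++e^{\ii\chi}\overline{p_m^-}.
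\]
The coordinates $(v^\theta,v^y,(v^m)_m)=d\Phi^{-1}v$ of a vector $v\in H^2$ are given by
\begin{equation}\label{coord}
v^\theta_i=\varpi(Y_i,v),\qquad v^y_i=\varpi(v,\partial_iU),\qquad 2\im(v^me^{\ii\chi})=\varpi(v,W_m).
\end{equation}
Let $D$ be the derivative along the linear flow in which $\theta$ has velocity $\omega$ and the phase of each $W_m$ has velocity $\Omega_m$. Put $\cL=D+\ii(-\Delta+f'(U))$. Since $-\Delta+f'(U)$ is symmetric,
\begin{equation}\label{green}
D\varpi(v,w)=\varpi(\cL v,w)+\varpi(v,\cL w).
\end{equation}
Let $A=\partial_y^2P(\theta,0,0)$. Differentiating \eqref{conj} gives $\cL\partial_iU=0$, $\cL Y=-A\,\partial_\theta U$ and $\cL W_m=0$. By \eqref{coord} and \eqref{green}, the equation $\cL v=g$ therefore implies
\begin{equation}\label{lin}
Dv^\theta=Av^y+g^\theta,\qquad (D+\ii\Omega_m)v^m=g^m .
\end{equation}

\begin{lem}[Floquet solutions]\label{lemW}
The following estimates hold uniformly in $\omega\in\Pi$ and $m\in\cN$.
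\begin{enumerate}
\item For $\theta$ in a fixed complex strip, and pointwise in $r$,
\[
p_m^+=h_m(\theta)e_m+O(\hat e_m/m),\qquad p_m^-=O(\hat e_m/m),\qquad h_m=O(1).
\]
For real $\theta$ we have $|h_m|=1+O(1/m)$.
\item There are bounded vectors $k_m\in\Z^n$ such that
\[
\Omega_m=\pi^2m^2+k_m\cdot\omega+c_0+O(1/m),\qquad c_0:=(q+1)\Av\int_0^1|U|^{2q}\,dr .
\]
Consequently $c\in c_0+\Z^n\cdot\omega$, and the same expansion holds with $c$ in place of $c_0$ and other bounded vectors $k_m$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemW}]
Cauchy's estimate gives $\|p_m^\pm\|_{H^2}\lesssim m^2$ on a strip, so we may assume that $m$ is large. Write $f'(U)w=Vw+V_1\bar w$, where $V=(q+1)|U|^{2q}$. The tori fill a compact subset of $\cO$. By Lemma \ref{lemF}, the functions $V$, $V_1$ and $\bar V_1$ thus extend to a fixed strip, with uniform bounds in $\mathcal A$. The equation $\cL W_m=0$ reads
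\begin{equation}\label{floq}
(\Omega_m+\ii\omega\cdot\partial_\theta+\Delta)p_m^+=Vp_m^++V_1p_m^-,\qquad
(-\Omega_m-\ii\omega\cdot\partial_\theta+\Delta)p_m^-=Vp_m^-+\bar V_1p_m^+ .
\end{equation}
Let $h_m$ be the coefficient of $e_m$ in $p_m^+$. Then $h_m=O(1)$.

Expand in the functions $e^{\ii k\cdot\theta}e_i$. On a narrower strip, the terms with $|k|>\sqrt m$ contribute $O(1/m)$ in $H^2$, hence in $L^\infty$. For $|k|\le\sqrt m$, the two operators on the left of \eqref{floq} have symbols of modulus $\gtrsim|m^2-i^2|$ and $\gtrsim m^2+i^2$ respectively. The right sides are $O(m^2)$ in $H^2$, and $i^2|m^2-i^2|\gtrsim m^2$ for $i\ne m$. It follows that $p_m^\pm=O(1)$ in $L^2$ on a narrower strip.

The right sides of \eqref{floq} are then $O(1)$ in $L^2$. Divide by the symbols again and narrow the strip once more. The pointwise bounds in (1) follow from Cauchy--Schwarz and
\[
\sum_{i\ne m}\frac{\hat e_i^2}{(m^2-i^2)^2}+\sum_i\frac{\hat e_i^2}{(m^2+i^2)^2}\lesssim\min\Big(1,\frac1{m^2r^2}\Big)=\frac{\hat e_m^2}{m^2}.
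\]
As $\Phi$ is symplectic, $\varpi(W_m,\partial_\chi W_m)=2$, that is, $\|p_m^+\|_{L^2}^2-\|p_m^-\|_{L^2}^2=1$. Since $\|\hat e_m\|_{L^2}\le1$, this gives $|h_m|=1+O(1/m)$.

For (2), take the $e_m$ component of the first equation in \eqref{floq}. Because $V\in H^1(0,1)$, we have $\int_\Theta Ve_m^2=\int_0^1V\,dr+O(1/m)$. So, for real $\theta$,
\[
\Omega_m-\pi^2m^2+\ii\,\frac{\omega\cdot\partial_\theta h_m}{h_m}=\int_0^1V\,dr+O(1/m).
\]
Averaging gives (2), where $k_m$ is the vector of winding numbers of $h_m$. It is bounded because $\partial_\theta h_m=O(1)$.
\end{proof}

\section{Local theory near the ground states}\label{secQ}

\begin{prop}\label{prop1}
Let $I\subset(\pi^2,\infty)$ be a compact interval and $0<\delta<|I|$. There is a nonresonant $1$-family over a set $\Pi\subset I$, with $|I\setminus\Pi|<\delta$ and $U_\lambda(\theta)=e^{-\ii\theta}Q_\lambda$.
\end{prop}

\subsection{Ground states}
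For $\lambda>\pi^2$, problem \eqref{eqQ} has exactly one bounded positive solution $Q=Q_\lambda$ \cite{BO}, which is therefore radial. Sub- and supersolutions give
\begin{equation}\label{Qb}
(\lambda-\pi^2)^{1/(2q)}\,e_1/\|e_1\|_{L^\infty}\le Q\le\lambda^{1/(2q)}.
\end{equation}
In particular $Q\in\cO$. On real radial functions, define
\[
L_-=-\Delta+Q^{2q}-\lambda,\qquad L_+=L_-+2qQ^{2q}.
\]
Since $Q>0$ and $L_-Q=0$, we have $L_-\ge0$ with kernel $\R Q$, and $L_+>0$. By Lemma \ref{lemF} and the implicit function theorem, $Q$ is analytic in $\lambda$ and $\partial_\lambda Q=L_+^{-1}Q$. Hence
\begin{equation}\label{mono}
M':=\partial_\lambda M(Q)=2\langle Q,L_+^{-1}Q\rangle>0,\qquad\partial_\lambda E(Q)=\tfrac\lambda2M'>0 .
\end{equation}
We put $Y=\partial_\lambda Q/M'$, so that $2\langle Q,Y\rangle=1$ and $L_+Y=Q/M'$.

From \eqref{eqQ} we get $\|Q\|_{L^{2q+2}}^{2q+2}\le(\lambda-\pi^2)\|Q\|_{L^2}^2$ and $\|\Delta Q\|_{L^2}\le\lambda\|Q\|_{L^2}$. So $Q_\lambda\to0$ in $H^2$ as $\lambda\downarrow\pi^2$. With \eqref{Qb}, this shows that $\lambda\mapsto M(Q_\lambda)$ is a diffeomorphism of $(\pi^2,\infty)$ onto $(0,\infty)$.

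\begin{lem}\label{lemc}
The analytic function $\lambda\mapsto\int_0^1Q_\lambda^{2q}\,dr$ is not affine.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemc}]
Let $g=\lambda-Q^{2q}\in[0,\lambda]$ and $v=\lambda^{-1/(2q)}rQ\in[0,1]$, so that $-v''=gv$. It suffices to prove that $\lambda^{1/2}\lesssim\int_0^1g\,dr\lesssim\lambda^{2/3}$ for large $\lambda$.

From $|v|\le1$ and $|v''|\le\lambda$ we get $|v'|\lesssim\lambda^{1/2}$. Since $v(1)=0$, it follows that $g\ge\lambda/2$ on an interval of length $\gtrsim\lambda^{-1/2}$. This is the lower bound.

Next, $v$ is concave, so $v\ge\|v\|_{L^\infty}\min(r,1-r)$. Testing the equation against $\sin\pi r$ then gives $\int_0^1g\min(r,1-r)^2dr\lesssim1$. Splitting the integral of $g$ at distance $\lambda^{-1/3}$ from the endpoints gives the upper bound.
\end{proof}

\subsection{The linearized spectrum}

\begin{lem}\label{lemS}
There are numbers $0<\Omega_2<\Omega_3<\cdots$ and real functions $A_m,B_m\in H^2$, all analytic in $\lambda\in(\pi^2,\infty)$, such that
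\begin{equation}\label{AB}
L_+A_m=\Omega_mB_m,\quad L_-B_m=\Omega_mA_m,\quad\langle A_m,B_{m'}\rangle=\delta_{mm'},\quad\langle A_m,Q\rangle=\langle B_m,Y\rangle=0 .
\end{equation}
Uniformly on a complex neighborhood of $I$,
\begin{equation}\label{high}
\Omega_m=\pi^2m^2+O(1),\qquad\|A_m-e_m\|_{H^2}+\|B_m-e_m\|_{H^2}=O(m).
\end{equation}
For fixed $m$, we have $\Omega_m=O(\lambda^{1/2})$ as $\lambda\to\infty$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemS}]
Consider the operator $\mathcal B(A,B)=(L_-B,L_+A)$, which has compact resolvent. It is nilpotent on the span of $(Y,0)$ and $(0,Q)$. The complement $\{A\perp Q,\ B\perp Y\}$ is invariant. There $\mathcal B$ is injective, and symmetric for the positive definite form $\langle L_+A,A\rangle+\langle L_-B,B\rangle$. So $0$ has algebraic multiplicity $2$, and the other eigenvalues are real and semisimple. Changing the sign of $B$ shows that they come in pairs $\pm\Omega$.

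\emph{Simplicity.} After multiplication by $r$, the operators $L_\pm$ become Schr\"odinger operators on $(0,1)$. Let $K_\pm$ be the Volterra operators that invert $-L_\pm$ with zero Cauchy data at $r=0$. The kernel $K_\pm(\cdot,r')$ solves the homogeneous equation with value $0$ and slope $1$ at $r'$. It is positive for $0<r'<r\le1$. Indeed, a zero would make $0$ a Dirichlet eigenvalue on a proper subinterval, which contradicts $L_\pm\ge0$.

If $\Omega>0$ were a multiple eigenvalue, some real eigenvector would satisfy $(rA)'(0)=0$. Then $(rB)'(0)\ne0$, and we may normalize it to be $(rQ)'(0)$. We obtain
\[
rA=-\Omega K_+(rB),\qquad rB=rQ-\Omega K_-(rA)=rQ+\Omega^2K_-K_+(rB).
\]
The Neumann series gives $rB\ge\Omega^2K_-K_+(rQ)$, which is positive at $r=1$. This violates the boundary condition. So the positive eigenvalues are simple, hence analytic in $\lambda$, and we label them $\Omega_2<\Omega_3<\cdots$.

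The symmetry of $L_\pm$ gives $(\Omega_m^2-\Omega_{m'}^2)\langle A_m,B_{m'}\rangle=0$. Also $\Omega_m\langle A_m,B_m\rangle=\langle L_+A_m,A_m\rangle>0$. So \eqref{AB} can be arranged.

\emph{High modes.} Both in $L^2\times L^2$ and in $H^2\times H^2$, the operator $\mathcal B$ is a bounded perturbation of the self-adjoint operator $(A,B)\mapsto(-\Delta B,-\Delta A)$, uniformly for complex $\lambda$ near $I$. The latter has simple eigenvalues $\pm\pi^2m^2$, with eigenvectors $(e_m,\pm e_m)$. For large $m$ its resolvent is $O(1/m)$ on the circles $|z|=\pi^2(m+\frac12)^2$ and $|z-\pi^2m^2|=m$. So $\mathcal B$ has $2m$ eigenvalues inside the first circle and one inside the second, which must be $\Omega_m$. It lies within $O(1)$ of $\pi^2m^2$, and the Riesz projections for the second circle differ by $O(1/m)$ in both spaces. This proves \eqref{high}.

\emph{Large $\lambda$.} The numbers $\Omega_m^2$, $m\ge2$, are the successive min-max values of $\langle L_+A,A\rangle/\langle L_-^{-1}A,A\rangle$ on $Q^\perp$. By \eqref{Qb}, $L_-\le-\Delta$ and $L_+\le L_-+2q\lambda$. Testing on the span of the eigenfunctions of $L_-$ numbered $2,\dots,m$ gives $\Omega_m^2\le\pi^2m^2(\pi^2m^2+2q\lambda)$.
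\end{proof}

\subsection{The first family}

\begin{proof}[Proof of Proposition \ref{prop1}]
Take $\cN=\{2,3,\dots\}$ and
\[
\Psi z=\sum_m(A_m\re z_m+\ii B_m\im z_m).
\]
By \eqref{high}, $z\mapsto\Psi z-\sum z_me_m$ is Hilbert--Schmidt from $\hh$ to $H^2$, and it is analytic in $\lambda$. So the map $(\vartheta,\sigma,z)\mapsto-\ii\vartheta Q+\sigma Y+\Psi z$ from $\R^2\times\hh$ to $H^2$ is Fredholm of index $0$. It is symplectic by \eqref{AB}, hence injective, hence an isomorphism.

Define
\[
\Phi_\lambda(\theta,y,z)=e^{-\ii\theta}v,\qquad v=Q+\sigma Y+\Psi z,
\]
where $\sigma=\sigma(y,z)$ is the small solution of $M(v)=M(Q)+y$, that is, of $\sigma+\|\sigma Y+\Psi z\|_{L^2}^2=y$. Thus $\sigma$ has weight $\ge2$, and $\Phi_\lambda$ is a diffeomorphism near the circle. The primitive $\frac12\varpi(u,du)$ of $\varpi$ pulls back to $(M(Q)+y)\,d\theta+\frac12\varpi(v,dv)$. Since $\varpi(Y,\Psi z)=0$, the map $\Phi_\lambda$ is symplectic.

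Expanding $H-\lambda M$ at its critical point $Q$ and using \eqref{AB}, we find
\[
H\circ\Phi_\lambda=H(Q)+\lambda y+\sum_m\Omega_m|z_m|^2+\langle L_+Y,Y\rangle\sigma^2+R(\sigma Y+\Psi z),
\]
where $R$ is the cubic Taylor remainder of $2\int G$ at $Q$. The last two terms have weight $\ge3$ and contain no monomial $yz_m$ or $y\bar z_m$. They are regular, because the $L^2$ gradients of $R$ and $M$ are analytic maps into $H^2$ and the isomorphism above is symplectic. So we have a $1$-family over $I$.

Suppose that $k\lambda+l\cdot\Omega(\lambda)$, with $|l|\le2$, vanishes identically on $(\pi^2,\infty)$. Letting $\lambda\to\infty$ gives $k=0$. Then $l=0$, as the $\Omega_m$ are positive and distinct. By Lemma \ref{lemc}, no function $k\lambda+dc_0(\lambda)-\pi^2p$ with $d\ne0$ vanishes identically. By analyticity and Lemma \ref{lemW}(2), conditions (N0) and (N1) hold outside a countable set. Take for $\Pi$ a large compact subset of its complement in $I$.
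\end{proof}

\section{Normal form for one high mode}\label{secN}

Fix a nonresonant $n$-family. Let $L\ge1$ bound the Lipschitz constants of all the $\Omega_m$, and hence that of $c$. In this section, constants may depend on the family but not on the indices $j$ and $m$.

\subsection{Small divisors}
The new mode will be taken from
\[
J=\{2^h:h\in\N,\ \dist(2^h\sqrt2,\Z)\ge\tfrac14\}\cap\cN .
\]
This set is infinite, because $\sqrt2$ is irrational and doubling a number doubles its distance to $\Z$ as long as that distance is below $\frac14$. For $j\in J$ and $m,m'\ne j$, we have
\begin{equation}\label{arith}
|j^2-m^2|\ge j,\qquad|2j^2-m^2|\ge j/4,\qquad m^2+m'^2\ne2j^2 .
\end{equation}
The last assertion follows by descent: if $4$ divides $m^2+m'^2$, then $m$ and $m'$ are even.

Let $a\in\Z$, and let $l$ be supported in $\cN\setminus\{j\}$. We call $(a,l)$ \emph{admissible} in the following cases:
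\begin{itemize}
\item $l=0$ and $|a|\le6$;
\item $|l|=1$ and $|a|\le4$;
\item $|l|=2$ and $|a|\le2$;
\item $|l|=2$, $|a|\in\{3,4\}$, and all indices in the support of $l$ are at least $j/4$.
\end{itemize}
Let $\Pi^j$ be the compact set of $\omega\in\Pi$ such that
\begin{align}
|k\cdot\omega+a\Omega_j+l\cdot\Omega|&\ge j^{-1/2}\,\frac{\langle aj^2+[l]\rangle}{\langle k\rangle^{n+3}}&&\text{for $(a,l)$ admissible, }(k,a,l)\ne0,\label{D1}\\
\dist(k\cdot\omega-2d\Omega_j+dc,\ \pi^2\Z)&\ge j^{-1/2}&&\text{for }|k|\le24L,\ 1\le|d|\le4 .\label{D2}
\end{align}

\begin{lem}\label{lemD}
We have $|\Pi\setminus\Pi^j|\to0$ as $j\to\infty$ in $J$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemD}]
Let $g=k\cdot\omega+a\Omega_j+l\cdot\Omega$ and $p=aj^2+[l]$. Since $g=\pi^2p+O(\langle k\rangle)$, condition \eqref{D1} can fail only if $|p|\lesssim\langle k\rangle$.

\emph{Case 1: $|k|\ge16L$.} In the direction of $k$, the function $g$ increases at rate at least $|k|/2$. So \eqref{D1} fails on a set of measure $\lesssim j^{-1/2}\langle k\rangle^{-n-3}$. By the divisor bound, a nonzero integer $b$ has $O(|b|^{1/8})$ representations as a sum or a difference of two squares. Also, $[l]=0$ forces $l=0$. Hence $O(j^{1/4}\langle k\rangle^2)$ pairs $(a,l)$ have $|p|\lesssim\langle k\rangle$. Summing over $k$, we lose measure $O(j^{-1/4})$.

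\emph{Case 2: $|k|<16L$.} Now $p$ is bounded. Fix $\omega$ satisfying (N1) and such that $k'\cdot\omega\notin\pi^2\Z$ for all $k'\ne0$. Almost every $\omega$ is of this kind. It suffices to show that $|g|$ and the left side of \eqref{D2} stay away from zero as $j\to\infty$.

If $a=0$, only finitely many $(k,l)$ occur, and (N0) applies. Otherwise we may assume $a>0$. For large $j$, the sequence $l$ then has a negative entry. All indices in its support tend to infinity with $j$. This is clear if $|l|=1$ or $a\ge3$, and in the remaining case it follows from the first two inequalities in \eqref{arith}. By Lemma \ref{lemW}(2),
\[
g=k'\cdot\omega+dc+\pi^2p+o(1),\qquad d=a+\sum l_m\in[-1,4],
\]
where $(k',p)$ ranges over a finite set. If $d\ne0$, we use (N1). If $d=0$, then $p=j^2-m^2$ or $p=2j^2-m^2-m'^2$. So $p\ne0$ by \eqref{arith}, and therefore $k'\cdot\omega+\pi^2p\ne0$.

Finally, modulo $\pi^2\Z$, the expression in \eqref{D2} equals $k'\cdot\omega-dc+o(1)$ with $k'$ bounded. So (N1) applies again.
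\end{proof}

\subsection{The normal form}
Let $\omega\in\Pi^j$ and $\zeta=z_j$. We apply Lemma \ref{lemAv} in weights $3,4,5,6$, in this order, to the types
\begin{equation}\label{types}
\zeta^a\ (a\le6),\qquad\zeta^az'\ (a\le4),\qquad\zeta^ay\ (a\le3),\qquad\zeta^az'^2\ (a\le2),\qquad\zeta^ayz'\ (a\le2).
\end{equation}
Their harmonics are covered by \eqref{D1}. We obtain a chart $\tilde\Phi=\Phi\circ B$, on a domain depending on $j$, with
\begin{equation}\label{NF}
H\circ\tilde\Phi=\mathrm{const}+N+|\zeta|^2\Big(\bb\cdot y+\frac{T_j}2|\zeta|^2+\sum_{m\ne j}T_m|z_m|^2\Big)+T_*|\zeta|^6+R .
\end{equation}
Here $R$ is regular of weight $\ge3$ and has no monomials of the types \eqref{types}. The coefficients $\bb\in\R^n$, $(T_m)\in\ell^\infty$ and $T_*$ depend on $j$ and are Lipschitz in $\omega$.

Since $P$ has no monomials of type $\zeta y$ or $yz'$, every generator used has degree at least $3$ in $(y,z,\bar z)$. Hence $d\tilde\Phi=d\Phi$ on the torus.

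\subsection{The twist}
Define
\[
\kappa(\omega)=\frac{\pi^2}2q^2(q+1)\,\Av|U_\omega(\theta)|^{2q-2}\Big|_{r=0}.
\]
This function is continuous, and it is positive because $U_\omega(\theta)\in\cO$. So it is bounded below on $\Pi$.

\begin{prop}\label{propT}
As $j\to\infty$ in $J$, uniformly in $\omega\in\Pi^j$ and $m\in\cN\setminus\{j\}$,
\[
\bb=O(1),\qquad T_j=\kappa j+o(j),\qquad T_m=2\kappa\min(j,m)+o(j).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{propT}]
\emph{Step 1: formulas for the coefficients.} For small real $\epsilon$ and $\eta$, let
\begin{align*}
\cU&=\tilde\Phi(\theta,0,\epsilon e^{-\ii\varphi}\mathbf 1_j+\eta e^{-\ii\chi}\mathbf 1_m)\\
&=U+\epsilon W_j+\eta W_m+\epsilon^2U_{20}+\epsilon\eta U_{11}+\epsilon^3U_{30}+\epsilon^2\eta U_{21}+\cdots,
\end{align*}
where $W_j=W_j(\theta,\varphi)$ and $W_m=W_m(\theta,\chi)$. The $(\varphi,\chi)$-harmonics of $U_{20}$ are $(0,0)$ and $(\pm2,0)$. Those of $U_{11}$ are $(\pm1,\pm1)$. By \eqref{conj} for $\tilde\Phi$, and by \eqref{NF},
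\[
\big(D+\epsilon^2(\bb\cdot\partial_\theta+T_j\partial_\varphi+T_m\partial_\chi)\big)\cU=\ii(\Delta\cU-f(\cU))
\]
up to terms divisible by $\epsilon^4$, $\epsilon^3\eta$ or $\eta^2$. With the derivatives of $f$ evaluated at $U$, comparison of coefficients gives
\begin{align}
\cL U_{20}+\bb\cdot\partial_\theta U&=-\tfrac\ii2f''[W_j,W_j],\qquad\qquad\cL U_{11}=-\ii f''[W_j,W_m],\label{o2}\\
\cL U_{30}+(\bb\cdot\partial_\theta+T_j\partial_\varphi)W_j&=-\ii f''[W_j,U_{20}]-\tfrac\ii6f'''[W_j,W_j,W_j],\notag\\
\cL U_{21}+(\bb\cdot\partial_\theta+T_m\partial_\chi)W_m&=-\ii f''[W_j,U_{11}]-\ii f''[W_m,U_{20}]-\tfrac\ii2f'''[W_j,W_j,W_m].\notag
\end{align}
Let $G_p(v_1,\dots,v_p)=\int_\Theta G^{(p)}(U)[v_1,\dots,v_p]$. By \eqref{green}, $\Av\varpi(W_j,\cL v)=\Av\varpi(W_m,\cL v)=0$ for any $v$. Pairing the last two equations with $W_j$ and $W_m$ respectively, we get
\begin{align}
T_j&=\Av\Big(\tfrac16G_4(W_j,W_j,W_j,W_j)+G_3(W_j,W_j,U_{20})-\tfrac12\varpi(W_j,\bb\cdot\partial_\theta W_j)\Big),\label{Tj}\\
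T_m&=\Av\Big(\tfrac12G_4(W_j,W_j,W_m,W_m)+G_3(W_j,W_m,U_{11})\label{Tm}\\
&\qquad\qquad+G_3(W_m,W_m,U_{20})-\tfrac12\varpi(W_m,\bb\cdot\partial_\theta W_m)\Big).\notag
\end{align}

\emph{Step 2: the second order terms.} By Lemma \ref{lemW}, $|W_i|+|\partial_\theta W_i|\lesssim\hat e_i\le1/r$ on a fixed strip. The vectors $\partial_iU$ and $Y_i$ are bounded functions. Since $\int_0^1\hat e_i\,dr\lesssim\log(2i)$, on this strip we have
\begin{equation}\label{G3}
|G_3(W_{i_1},W_{i_2},W_{i_3})|\lesssim\log(2\min(i_1,i_2,i_3)),\qquad|G_3(W_{i_1},W_{i_2},v)|\lesssim\|v\|_{L^\infty}.
\end{equation}
By \eqref{coord}, the right sides in \eqref{o2} therefore have coordinates $g^\theta=O(1)$ and $g^i=O(\log j)$, for all $i\in\cN$.

As $\tilde\Phi$ is symplectic, $\varpi(\partial_\epsilon\cU,\partial_\theta\cU)=\varpi(\partial_\eta\cU,\partial_\theta\cU)=0$. The coefficients of $\epsilon$ give
\[
U_{20}^y=-\tfrac12\varpi(W_j,\partial_\theta W_j)=O(1),\qquad U_{11}^y=-\varpi(W_m,\partial_\theta W_j)=O(1).
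\]
We now apply \eqref{lin} to \eqref{o2}. Averaging the first equation in \eqref{lin} gives $\bb=\Av(AU_{20}^y+g^\theta)=O(1)$. In particular, the terms of \eqref{Tj} and \eqref{Tm} that contain $\bb$ are $O(1)$.

The other Fourier coefficients are found by dividing by $k\cdot\omega+a\Omega_j+a'\Omega_m$ or by $k\cdot\omega+a\Omega_j+a'\Omega_m+\Omega_i$, where $(a,a')$ is one of the harmonics listed in Step 1. All these divisors are covered by \eqref{D1}, including those with $i=j$ or $i=m$. Since the Fourier coefficients decay exponentially in $k$, for real angles we obtain
\begin{gather*}
|U_{20}^\theta-\Av U_{20}^\theta|+|U_{11}^\theta|\lesssim j^{1/2},\\
|U_{20}^i|\lesssim\sum_{a\in\{0,\pm2\}}\frac{j^{1/2}\log j}{\langle aj^2+i^2\rangle},\qquad|U_{11}^i|\lesssim\sum_{\pm,\pm}\frac{j^{1/2}\log j}{\langle\pm j^2\pm m^2+i^2\rangle}.
\end{gather*}
The constant $\Av U_{20}^\theta$ does not contribute to \eqref{Tj} or \eqref{Tm}. Indeed, differentiating $\cL W_m=0$ gives $\cL\partial_iW_m=-\ii f''[\partial_iU,W_m]$. Hence $\Av G_3(W_m,W_m,\partial_iU)=0$, and likewise for $W_j$.

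We have $\sum_i\langle p+i^2\rangle^{-1}\lesssim1$ uniformly in $p\in\Z$, and $\sum_i\log(2i)\langle aj^2+i^2\rangle^{-1}\lesssim\log j$ for $|a|\le2$. Expanding $U_{20}$ and $U_{11}$ in the frame and using \eqref{G3}, we conclude that the averages of all the $G_3$ terms in \eqref{Tj} and \eqref{Tm} are $O(j^{1/2}\log^2j)$.

\emph{Step 3: the quartic terms.} We have $\int_\Theta\hat e_j^2\hat e_m^2\lesssim\min(j,m)$. By Lemma \ref{lemW}(1), up to an error $O(1)$, we may replace $W_j$ and $W_m$ by $e^{-\ii\varphi}h_je_j$ and $e^{-\ii\chi}h_me_m$ with $|h_j|=|h_m|=1$.

For independent uniform unit vectors $v,w\in\R^2$, the means of $G^{(4)}[v,v,v,v]$ and $G^{(4)}[v,v,w,w]$ are $\frac38\Delta_u^2G$ and $\frac14\Delta_u^2G$. Here $\Delta_u^2G=8q^2(q+1)|u|^{2q-2}$. With $K(r)=\Av\Delta_u^2G(U)$, we get
\[
T_j=\frac1{16}\int_\Theta Ke_j^4+o(j),\qquad T_m=\frac18\int_\Theta Ke_j^2e_m^2+o(j).
\]
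The function $K$ is continuous, uniformly in $\omega$, and $r^2e_j^2e_m^2\lesssim\hat e_j^2$. So replacing $K$ by $K(0)$ and $(0,1)$ by $(0,\infty)$ costs $o(j)$, uniformly in $m$. To finish, use $\pi^2K(0)=16\kappa$ and
\[
\int_0^\infty\frac{4\sin^2(j\pi r)\sin^2(m\pi r)}{r^2}\,dr=\pi^2\min(j,m),
\]
which also holds for $m=j$.
\end{proof}

\section{Infinite dimensional tori}\label{secT}

\subsection{Adding one frequency}

\begin{prop}\label{propI}
Consider a nonresonant $n$-family over $\Pi$ with tori $U_\omega$, and let $0<\delta<|\Pi|$. There are a compact set $\Xi\subset\Pi\times[1,2]$ with $|\Xi|>|\Pi|-\delta$, a bi-Lipschitz map $\omega':\Xi\to\R^{n+1}$, and a nonresonant $(n+1)$-family over $\omega'(\Xi)$ with tori $U'_{\omega'}$, such that:
\begin{enumerate}
\item on $\Xi$, we have $|(\omega_1',\dots,\omega_n')-\omega|<\delta$ and
\[
\|U'_{\omega'}-U_\omega\|_{C^1(\T^{n+1},H^2)}+\|U'_{\omega'}-U_\omega\|_{C(\T^{n+1},H^4)}<\delta;
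\]
\item when the variable in $[1,2]$ is fixed, $M(U'_{\omega'})-M(U_\omega)$ and $E(U'_{\omega'})-E(U_\omega)$ are $\delta$-Lipschitz in $\omega$.
\end{enumerate}
\end{prop}

Note that $M$ and $E$ are constant on each torus, since its orbits are dense by (N0).

\begin{proof}[Proof of Proposition \ref{propI}]
Put $\gamma_m=2\min(j,m)/j$. By Lemma \ref{lemD} and Proposition \ref{propT}, we can fix $j\in J$ such that $|\Pi\setminus\Pi^j|<\delta/2$ and, on $\Pi^j$,
\begin{equation}\label{choice}
\kappa j\ge5,\qquad\max\Big(|\bb|,\ |T_j-\kappa j|,\ \sup_{m\ne j}|T_m-\kappa j\gamma_m|\Big)\le\frac{\kappa j}{200L}.
\end{equation}
From now on, constants may depend on $j$. We shall choose first a small $\alpha_0>0$, and then a small $\xi_0>0$. The symbol $o(1)$ refers to $\xi_0\to0$ with $j$ and $\alpha_0$ fixed. Set
\[
\rho=\xi_0^{7/6},\qquad\alpha=\alpha_0\xi_0,\qquad\mathcal P=\Pi^j\times[\xi_0,2\xi_0].
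\]

\emph{Step 1: the perturbation.} For $(\omega,\xi)\in\mathcal P$, let $C_\xi$ be the symplectic substitution $\zeta=\sqrt{\xi+y_{n+1}}\,e^{-\ii\theta_{n+1}}$. It turns \eqref{NF} into $\mathrm{const}+N'+P'$, with
\[
N'=(\omega+\xi\bb)\cdot y+(\Omega_j+\xi T_j)y_{n+1}+\sum_{m\ne j}(\Omega_m+\xi T_m)|z_m|^2 .
\]
We work on $D(2s,2\rho)$, with $s>0$ small and independent of $\xi_0$. There $|\zeta|+|\bar\zeta|\lesssim\xi_0^{1/2}$. Split $R$ into its parts of weight $0$, $1$, $2$ and $\ge3$ in $(y,z')$. Since the types \eqref{types} are absent,
\[
|P'|\lesssim\xi_0^{7/2}+\xi_0^{5/2}\rho+\xi_0^{3/2}\rho^2+\rho^3\lesssim\rho^3,\qquad\|\partial_{z'}P'\|+\|\partial_{\bar z'}P'\|\lesssim\xi_0^{5/2}+\xi_0^{3/2}\rho+\rho^2\lesssim\rho^2 .
\]
These bounds include the terms of size $O(\rho^4+\xi_0^2\rho^2)$ left over from the explicit part of \eqref{NF}. They also hold for Lipschitz constants in $\omega$, and for complex $\xi$ within $\xi_0/2$ of $[\xi_0,2\xi_0]$. By Cauchy's estimates, the quantity $\varepsilon$ of Theorem \ref{KAM}, computed on $D(s,\rho)$, satisfies
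\begin{equation}\label{eps}
\varepsilon\lesssim\xi_0^{7/6},\qquad\text{so that}\qquad\varepsilon/\alpha=o(1),\qquad\xi_0\varepsilon/\alpha^2=o(1).
\end{equation}

\emph{Step 2: transversality.} Consider any frequencies on $\mathcal P$ of the form
\begin{equation}\label{freq}
\omega'=(\omega+\xi\bb,\ \Omega_j+\xi T_j)+o(1),\qquad\Omega_m'=\Omega_m+\xi T_m+o(1),
\end{equation}
where the errors are small in both supremum and Lipschitz norms, uniformly in $m$. This covers the frequencies of $N'$. By \eqref{eps}, it also covers all those produced by Theorem \ref{KAM}. We add an index $\infty$, with $\gamma_\infty=2$ and
\[
\Omega'_\infty=c':=\limsup_m(\Omega_m'-\pi^2m^2).
\]

\begin{claim}\label{claim}
Let $(k,a)\in\Z^n\times\Z$, and let $l$ be supported in $(\cN\setminus\{j\})\cup\{\infty\}$ with $|l|\le4$. Put $g=(k,a)\cdot\omega'+l\cdot\Omega'$. Suppose that
\begin{equation}\label{trans}
|k|\ge2L(|a|+4)\qquad\text{or}\qquad|a+l\cdot\gamma|\ge\frac{|a|+4}{14}.
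\end{equation}
Then, for small $\xi_0$, we have $|\{|g-x|\le\beta\}|\lesssim\beta$ for all $x\in\R$ and $\beta\ge0$, uniformly in $(k,a,l)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim}]
By Fubini's theorem, it suffices to find a direction along which all difference quotients of $g$ have modulus at least $1$. Under the first condition, take the direction $(k,0)$. The quotients are at least $|k|-L(|a|+4)-o(1)|k|\ge|k|/4$.

If the first condition fails, take the $\xi$ direction. A difference quotient of $c'$ lies between the lower and upper limits of the corresponding quotients of the $\Omega'_m$. So, by \eqref{choice}, the quotients of $g$ differ from $\kappa j(a+l\cdot\gamma)$ by at most $(\frac3{200}+o(1))\kappa j(|a|+4)$. Their modulus is therefore at least $\kappa j(|a|+4)/20\ge1$.
\end{proof}

The map $\omega'$ is also bi-Lipschitz. Indeed, the increments between two parameters, denoted by $\Delta$, satisfy
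\[
2L|\Delta(\omega'_1,\dots,\omega'_n)|+|\Delta\omega'_{n+1}|\ge(L-o(1))|\Delta\omega|+(T_j-2L|\bb|-o(1))|\Delta\xi|,
\]
and $T_j-2L|\bb|\ge4$ by \eqref{choice}.

\emph{Step 3: the KAM theorem.} Let $(k,a,l)\ne0$, with $|l|\le2$ and $l$ supported in $\cN\setminus\{j\}$. If $(a,l)$ is not admissible, then either $|a|\ge5$ and $|l\cdot\gamma|\le4$, or $|a|\in\{3,4\}$ and $|l\cdot\gamma|\le\frac52$. In both cases the second condition in \eqref{trans} holds. So if \eqref{trans} fails, then $(a,l)$ is admissible and $|k|<20L$. In that case \eqref{D1} gives, for small $\xi_0$,
\begin{equation}\label{away}
|g|\gtrsim\langle[l]\rangle\quad\text{on all of }\mathcal P .
\end{equation}
This also holds whenever $(k,a)=0$. With Claim \ref{claim} and \eqref{eps}, all hypotheses of Theorem \ref{KAM} are now verified, with $d=n+1$. We obtain a compact set $\mathcal P_\alpha\subset\mathcal P$ and maps $\Gamma$.

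Write $\tilde k=(k,a)$. A resonant set in Theorem \ref{KAM}(2) is empty unless $\langle[l]\rangle\lesssim\langle\tilde k\rangle$, which leaves $O(\langle\tilde k\rangle^2)$ sequences $l$. By \eqref{away}, it is also empty unless \eqref{trans} holds. Claim \ref{claim} then yields
\[
|\mathcal P\setminus\mathcal P_\alpha|\lesssim\alpha\sum_{\tilde k\in\Z^{n+1}}\langle\tilde k\rangle^{4-(n+6)}\lesssim\alpha_0\xi_0 .
\]
The constant is independent of $\alpha_0$, provided $\xi_0$ is small enough. We fix $\alpha_0$ so that this measure is below $\delta\xi_0/2$, and put $\Xi=\{(\omega,\xi/\xi_0):(\omega,\xi)\in\mathcal P_\alpha\}$.

From now on $(\omega',\Omega')$ denote the final frequencies, and we use $\omega'$ as the new parameter. In the chart $\tilde\Phi\circ C_\xi\circ\Gamma$, the Hamiltonian is a normal form plus a regular term of weight $\ge3$. The final frequencies satisfy \eqref{final}. So Lemma \ref{lemAv} removes the monomials linear in both $y$ and $(z,\bar z)$, without moving the torus. We obtain an $(n+1)$-family satisfying (N0).

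\emph{Step 4: condition \textup{(N1)}.} Let $g=(k,a)\cdot\omega'+dc'$ with $1\le|d|\le4$. If \eqref{trans} holds, the set $\{g\in\pi^2\Z\}$ is null by Claim \ref{claim}. This is the case whenever $a\ne-2d$, since then
\[
|a+2d|\ge\max(1,|a|-8)\ge(|a|+4)/13 .
\]
So if \eqref{trans} fails, then $a=-2d$ and $|k|<24L$. But then $g=k\cdot\omega-2d\Omega_j+dc+o(1)$, which avoids $\pi^2\Z$ by \eqref{D2}. As $\omega'$ maps null sets to null sets, (N1) holds.

\emph{Step 5: comparison of the tori.} We have $U'=\tilde\Phi\circ C_\xi\circ\Gamma(\cdot,0,0)$. By Theorem \ref{KAM}(3) and \eqref{eps}, $U'-U=o(1)$ in $H^2$ on a strip independent of $\xi_0$, and hence in $C^1(\T^{n+1},H^2)$. Moreover $\Delta U'=f(U')-\ii\,\omega'\cdot\partial_\theta U'$, and $\omega'_{n+1}$ stays bounded. So $U'-U=o(1)$ in $H^4$ as well. This proves (1).

For (2), let $F$ be $M$ or $E$. We claim that $F\circ\tilde\Phi-F(U)$ has weight $\ge2$. For $E$ this follows from \eqref{NF}. For $M$ we need $\varpi(W_m,\ii U)=0$ for all $m$. Gauge invariance gives $\cL(\ii U)=0$, so $D$ annihilates this pairing by \eqref{green}. It only contains harmonics $e^{\ii(k\cdot\theta\pm\chi)}$, so it vanishes by (N0).

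Therefore $\tilde F=F\circ\tilde\Phi\circ C_\xi-F(U)$ and its Lipschitz constant in $\omega$ are $O(\xi_0)$ on $D(2s,2\rho)$. On $D(s,\rho)$, its differential is then $O(\xi_0)$ with respect to the norm $|\cdot|_\rho$ of Appendix \ref{secA}. For fixed $\xi$, the function $F(U')-F(U)=\tilde F(\Gamma(0,0,0))$ thus has Lipschitz constant $O(\xi_0+\xi_0\varepsilon/\alpha^2)$ in $\omega$. This is $o(1)$ by \eqref{eps}.
\end{proof}

\subsection{The infinite dimensional limit}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $\delta<|I|$. Start with the family of Proposition \ref{prop1}, over a set $\Xi_1\subset I$ with $|I\setminus\Xi_1|<\delta/2$. Suppose that we have a nonresonant $n$-family, parametrized in a bi-Lipschitz way by a compact set $\Xi_n\subset I\times[1,2]^{n-1}$, with frequencies $\omega^{(n)}$ and tori $U_n$. By compactness and (N0), there is $d_n>0$ such that, on $\Xi_n$,
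\begin{equation}\label{sep}
\begin{gathered}
\|U_n(\theta)-U_n(\theta')\|_{H^2}\ge d_n\quad\text{if }\dist(\theta,\theta')\ge1/n,\\
\|v\cdot\partial_\theta U_n\|_{H^2}\ge d_n|v|\quad(v\in\R^n),\qquad|k\cdot\omega^{(n)}|\ge d_n|k|\quad(k\in\Z^n,\ |k|\le n).
\end{gathered}
\end{equation}
(A separation condition like the first one is also used in \cite{Hu}.) Let $\delta_n=2^{-n-2}\min(\delta,d_1,\dots,d_n)$. Apply Proposition \ref{propI} with a tolerance so small that, in the parameters $\Xi_n\times[1,2]$, the loss of measure and the bounds (1) and (2) are all at most $\delta_n$. This defines $\Xi_{n+1}\subset\Xi_n\times[1,2]$.

Consider the points of $I\times[1,2]^{\N}$ whose projections lie in every $\Xi_n$. They form a compact set of product measure greater than $|I|-\delta$. By Fubini's theorem, some slice $\Lambda\subset I$ of this set has $|I\setminus\Lambda|<\delta$. On this slice each $\omega^{(n)}_i$ converges uniformly to a limit $\omega_i$, and $U_n$ converges uniformly in $H^4$ to a continuous map $U$. The derivatives $\partial_iU_n$ converge uniformly in $H^2$.

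The solutions $U_n(\theta+t\omega^{(n)})$ converge in $H^4$, locally uniformly in $t$, which gives (1). Since $\sum_{i\ge n}\delta_i\le d_n/4$, the inequalities \eqref{sep} persist for $U$ and $\omega$, in the first $n$ angles, with $d_n/2$ in place of $d_n$. As $n$ is arbitrary, (2) and (3) follow. Summing the $\delta_n$ gives (4) and (5).
\end{proof}

\section{Almost sure GWP: all real powers $q\ge1$}\label{secM}

\subsection{Uniqueness and continuity}
The next lemma is a version of Struwe's theorem \cite{St}. We include the proof for the regularity at hand.

\begin{lem}\label{lemU}
Let $u\in C(\R,H^4)\cap C^1(\R,H^2)$ be a solution of \eqref{NLS} that is bounded in $H^4$. Then \eqref{stab} holds for every energy solution $v$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemU}]
By the equation, $u$ and $u_t$ are bounded functions and $u_{tt}\in C(\R,L^2)$. Let $w=v-u$. It is bounded in $H^1_0\cap L^{2q+2}$, and $w_t$ is bounded in the dual space, which justifies the differentiations below. Since $\ii u_t=-\Delta u+f(u)$,
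\[
\mathcal E:=E(v)-E(u)-\langle\ii u_t,w\rangle=\frac12\|\nabla w\|_{L^2}^2+\int_\Theta\big(G(v)-G(u)-f(u)\cdot w\big).
\]
The last integrand is $\gtrsim|w|^{2q+2}$ by uniform convexity, and it is $\lesssim|w|^2+|w|^{2q+2}$. By Poincar\'e's inequality, $\mathcal E$ is comparable to $\mathcal D(w)$. Next,
\begin{align*}
\frac d{dt}\langle\ii u_t,w\rangle&=\langle-\Delta u_t+f'(u)u_t,w\rangle-\langle u_t,-\Delta w+f(v)-f(u)\rangle\\
&=-\langle u_t,f(v)-f(u)-f'(u)w\rangle .
\end{align*}
This is $O(\mathcal D(w))$, because $|f(v)-f(u)-f'(u)w|\lesssim|w|^2+|w|^{2q+1}$. Since $E(u)$ is constant and $E(v(t))\le E(v(0))$, we obtain $\mathcal E(t)\le\mathcal E(0)+C|\int_0^t\mathcal E|$. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{The invariant measure}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{The ensemble.} For $h\in\N$, let $I_h$ be the interval on which $M(Q_\lambda)\in[2^{-h},2^h]$. Apply Theorem \ref{thm2} on $I_h$, with a small $\delta_h\le2^{-h}$, to get $\Lambda_h$ and $U^h$. By \eqref{mono} and Theorem \ref{thm2}(5), the mass and the energy of $U^h(\lambda,\cdot)$ are bi-Lipschitz functions of $\lambda\in\Lambda_h$.

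In the variable $M(Q_\lambda)$, this mass is a perturbation of the identity that is small in supremum and Lipschitz norms, and it is defined outside a set of small measure. So, for small $\delta_h$, its range $S_h$ covers $[2^{-h},2^h]$ up to measure $2^{-h}$. Thus $\bigcup_hS_h$ has full measure in $(0,\infty)$. Put
\[
\Sigma=\bigcup_hU^h(\Lambda_h\times\T^{\N}).
\]
This set is invariant. Every solution in it is a continuous image of a linear flow on the compact group $\T^{\N}$, so it is almost periodic in $H^4$. The equation gives $u\in C^1(\R,H^2)$. This proves (2). Assertion (3) is Lemma \ref{lemU}. Continuity of the flow follows from local well-posedness in $H^2$.

\emph{The measure.} For $x\in\bigcup_hS_h$, take the least $h$ with $x\in S_h$, and the unique $\lambda\in\Lambda_h$ whose torus has mass $x$. Let $\mu_x$ be the image of Haar measure under $U^h(\lambda,\cdot)$. It is invariant and depends measurably on $x$. Define
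\[
\mu=\int_0^\infty\mu_x\,\mathfrak m(dx).
\]
Then (1) and (4) hold, and $M$ has law $\mathfrak m$. On each of countably many Borel sets, the energy is a bi-Lipschitz function of $x$. So its law is absolutely continuous, which proves (5).

\emph{The dimension.} Let $K\subset L^2$ be a Borel set of Hausdorff dimension less than $n$. Fix one of the tori $U=U^h(\lambda,\cdot)$, and fix $(\theta_i)_{i>n}$. By Theorem \ref{thm2}(3), the resulting map $\T^n\to L^2$ is locally bi-Lipschitz. The preimage of $K$ thus has dimension less than $n$, and so it is null. Fubini's theorem gives $\mu_x(K)=0$ for all $x$, whence $\mu(K)=0$.

Finally, suppose that a solution on this torus equals $F(t\nu)$, with $F:\T^d\to L^2$ continuous and $d$ finite. We may assume that $\nu$ has rationally independent components. Then $F$ takes values in the torus, on which $U^{-1}$ is continuous. For each $n$, the function $e^{\ii\theta_n}\circ U^{-1}\circ F$ is a continuous eigenfunction of the flow on $\T^d$, with frequency $\omega_n$. Hence $\omega_n\in\Z^d\cdot\nu$ for all $n$, which contradicts rational independence. This proves (6).
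\end{proof}

\begin{rmk}\label{rmkId}
Each main theorem of \cite{SY} contains an identity $\int\mathcal M\,d\mu=A_0/2$, where $A_0>0$ is a free parameter. In both cases $\mathcal M\gtrsim M$, the functional $\mathcal M$ is bounded on bounded subsets of $H^2$, and $\mathcal M(u)\to0$ as $u\to0$ in $H^2$. Hence $\int\mathcal M\,d\mu_x$ is finite and tends to infinity with $x$. It tends to zero as $x\to0$, because then $h\to\infty$ and $\lambda\to\pi^2$. So, for any $A_0>0$, the identity holds for a suitable $\mathfrak m$ with everywhere positive density.
\end{rmk}

\appendix

\section{A standard KAM theorem}\label{secA}

We use P\"oschel's theorem \cite[Theorem A]{Po}, together with the normal form around each torus that its proof produces. That form of the conclusion is stated in \cite[Theorem 5.1]{BB}. We specialize to quadratically growing frequencies and bounded perturbations, after rescaling time and relabelling $\cN$.

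For a vector $X$, put
\[
|X|_\rho=|X^\theta|+\rho^{-2}|X^y|+\rho^{-1}(\|X^z\|+\|X^{\bar z}\|).
\]
For a map, $|\cdot|_\rho$ denotes the supremum of this norm over the domain and the parameters, and $|\cdot|_\rho^{\rm lip}$ denotes the corresponding Lipschitz constant in the parameters.

\begin{thm}[KAM theorem]\label{KAM}
Let $\mathcal P\subset\R^d$ be compact and of positive measure. Let $N=\omega\cdot y+\sum_{m\in\cN}\Omega_m|z_m|^2$ be a Hamiltonian on $\T^d\times\R^d\times\hh$ whose frequencies depend on a parameter in $\mathcal P$. Below, $(k,l)$ ranges over nonzero pairs with $|l|\le2$. Assume that:
\begin{enumerate}
\item[(a)] $\omega$ is bi-Lipschitz, and the maps $\omega$ and $(\Omega_m-\pi^2m^2)_m\in\ell^\infty$ have Lipschitz constants at most $L_0$;
\item[(b)] each function $k\cdot\omega+l\cdot\Omega$ vanishes only on a null set, and vanishes nowhere if $k=0$.
\end{enumerate}
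Let $s>0$ and $\tau=d+5$. There are $\varepsilon_0,C>0$, depending only on $d$, $\cN$, $L_0$ and $s$, with the following property. Suppose that $P$ is regular on $D(s,\rho)$, that $0<\alpha,\rho\le1$, and that
\[
\varepsilon:=|X_P|_\rho+\alpha|X_P|_\rho^{\rm lip}\le\varepsilon_0\alpha .
\]
Then there are a compact set $\mathcal P_\alpha\subset\mathcal P$ and frequencies $(\omega^\nu,\Omega^\nu)$ on $\mathcal P$, for $\nu=0,1,\dots,\infty$, such that the following hold.
\begin{enumerate}
\item The maps $(\omega^\nu-\omega,\Omega^\nu-\Omega)$, with values in $\R^d\times\ell^\infty$, are bounded by $C\varepsilon$ and have Lipschitz constants at most $C\varepsilon/\alpha$.
\item The set $\mathcal P\setminus\mathcal P_\alpha$ is covered by resonant sets
\[
\{|k\cdot\omega^\nu+l\cdot\Omega^\nu|<C\alpha\langle[l]\rangle\langle k\rangle^{-\tau}\},
\]
where at most $C\langle k\rangle$ values of $\nu$ occur for each $k$. On $\mathcal P_\alpha$, the final frequencies satisfy
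\begin{equation}\label{final}
|k\cdot\omega^\infty+l\cdot\Omega^\infty|\ge C^{-1}\alpha\langle[l]\rangle\langle k\rangle^{-\tau}.
\end{equation}
\item For parameters in $\mathcal P_\alpha$, there are real analytic symplectic maps $\Gamma:D(s/4,\rho/4)\to D(s,\rho)$ with
\[
|\Gamma-\mathrm{id}|_\rho+\alpha|\Gamma-\mathrm{id}|_\rho^{\rm lip}\le C\varepsilon/\alpha
\]
and
\[
(N+P)\circ\Gamma=\mathrm{const}+\omega^\infty\cdot y+\sum_m\Omega^\infty_m|z_m|^2+P^\infty,
\]
where $P^\infty$ has weight $\ge3$. The $\theta$, $z$ and $y$ components of $\Gamma$ are polynomials in $(y,z,\bar z)$ of weight at most $0$, $1$ and $2$ respectively.
\end{enumerate}
\end{thm}

We also use two consequences of (3), both valid on a smaller domain. First, by Cauchy's estimates, $\Gamma$ is a diffeomorphism onto its image when $\varepsilon/\alpha$ is small. Second, $N\circ\Gamma$ contains only monomials of weight $\le2$. So $P^\infty$ is the part of weight $\ge3$ of $P\circ\Gamma$, and it is regular because $X_{P\circ\Gamma}=(d\Gamma)^{-1}X_P\circ\Gamma$.

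\end{document}
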